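\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theo}{Theorem}
\newtheorem{conj}{Conjecture}
\newtheorem{coro}{Corollary}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}[prop]{Lemma}
\numberwithin{equation}{section}
\DeclareMathOperator{\tr}{tr}
\newcommand{\R}{\mathbb R}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cT}{\mathcal T}
\newcommand{\cG}{\mathcal G}

\begin{document}
\begin{abstract}
We prove entropy rigidity theorems for contact Anosov flows in dimension at least five, without assuming that the flow is geodesic or reversible. A contact flow close to the geodesic flow of a closed real hyperbolic manifold of dimension at least three has Liouville measure of maximal entropy only if it is smoothly conjugate to that geodesic flow, up to a constant time change. On closed five-manifolds we obtain a global statement: every pinched contact Anosov flow whose Liouville measure has maximal entropy is algebraic. As an application, the action of the fundamental group of a closed hyperbolic manifold of dimension at least three on the sphere at infinity is locally rigid among smooth actions.
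\end{abstract}
\title{Katok's entropy conjecture for contact flows in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
\subsection{Statement of the problem}
Let $M$ be a closed connected manifold of dimension $2n+1$, and let $\alpha$ be a smooth contact form on $M$, with Reeb field $X$ and Reeb flow $\varphi_t$. We assume that $\varphi_t$ is Anosov, so that $\ker\alpha=E^u\oplus E^s$ is the sum of the unstable and stable bundles. The flow preserves the \emph{Liouville measure}, which is the normalization of $\alpha\wedge(d\alpha)^n$. Its entropy $\Ent_{\mathrm{Liou}}(\alpha)$ is at most the topological entropy $\Ent_{\mathrm{top}}(\alpha)$, and we study the equality case
\begin{equation}\label{eq:equality}
\Ent_{\mathrm{Liou}}(\alpha)=\Ent_{\mathrm{top}}(\alpha).
\end{equation}

Katok \cite{Ka} conjectured that, among geodesic flows of negatively curved Riemannian metrics, \eqref{eq:equality} singles out the locally symmetric ones. Since \eqref{eq:equality} does not refer to a metric, one expects a purely dynamical statement.

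\begin{conj}[Contact version of Katok's conjecture]\label{conj}
If a contact Anosov flow satisfies \eqref{eq:equality}, then up to finite covers and a constant time change it is smoothly conjugate to the geodesic flow of a negatively curved locally symmetric space.
\end{conj}

For $n=1$ this is a theorem of Foulon \cite{Fou}. Our first result is a local solution for every $n\geq2$.

\begin{theo}[Entropy rigidity near hyperbolic geodesic flows]\label{theo:local}
Let $M_0$ be a closed real hyperbolic manifold of dimension $n+1\geq3$, and let $\alpha_0$ be the Liouville form on its unit tangent bundle $SM_0$. There exist $N\in\mathbb N$ and $\epsilon>0$ with the following property. If $\alpha$ is a smooth contact form on $SM_0$ with $\|\alpha-\alpha_0\|_{C^N}<\epsilon$ which satisfies \eqref{eq:equality}, then its Reeb flow is $C^\infty$-conjugate to a constant time change of the geodesic flow of $M_0$, by a diffeomorphism homotopic to the identity.
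\end{theo}

In dimension five we need no reference flow. We say that $\varphi_t$ is \emph{pinched} if there are $C>0$ and $0<a\leq b<\frac98a$ such that
\begin{equation}\label{eq:pinched}
C^{-1}e^{at}|u|\leq|d\varphi_t\,u|\leq Ce^{bt}|u|,\qquad u\in E^u,\ t\geq0.
\end{equation}

\begin{theo}[Entropy rigidity in dimension five]\label{theo:five}
Let $\varphi_t$ be a smooth pinched contact Anosov flow on a closed five-manifold. Then \eqref{eq:equality} holds if and only if a finite cover of $\varphi_t$ is $C^\infty$-conjugate to a constant time change of the geodesic flow of a closed hyperbolic three-manifold.
\end{theo}

We do not prove Conjecture \ref{conj} in full. Our arguments use the pinching throughout, so they say nothing about flows near the complex, quaternionic or octonionic models. In dimension at least seven they are only local.

\subsection{Existing results}
Katok proved his conjecture for surfaces \cite{Ka}. In higher dimensions, Flaminio \cite{Fla} obtained an infinitesimal version at real hyperbolic metrics, and Humbert \cite{Hum} proved it near real and complex hyperbolic metrics. A recent preprint \cite{OAI} establishes it for all negatively curved Riemannian metrics in dimension at least three. We do not use these results.

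All of them concern Riemannian metrics. A perturbation of a metric is a symmetric two-tensor on $M_0$, and the proof in \cite{Hum} rests on elliptic estimates for such tensors. A perturbation of the contact form involves an arbitrary function on $SM_0$. Moreover, a Riemannian geodesic flow is conjugate to its inverse, so that $E^u$ and $E^s$ have the same regularity. A general contact flow has no such symmetry.

Outside the geodesic setting, Foulon's theorem was extended to volume preserving Anosov flows on three-manifolds by De Simoi, Leguil, Vinhage and Yang \cite{DLVY}. To our knowledge, Theorems \ref{theo:local} and \ref{theo:five} are the first results on Conjecture \ref{conj} for general contact flows in dimension greater than three. What was available is the classification under stronger hypotheses: smoothness of the Anosov splitting (Kanai \cite{Kan}, Benoist--Foulon--Labourie \cite{BFL}) or uniform quasiconformality (Sadovskaya \cite{Sad}). Our task is to deduce these hypotheses from \eqref{eq:equality}.

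\subsection{Entropy rigidity for Finsler metrics}
The geodesic flow of a Finsler metric is the Reeb flow of its Hilbert form. If the flag curvature lies in $[-b^2,-a^2]$, then \eqref{eq:pinched} holds by Riccati comparison. We thus obtain the following.

\begin{coro}
Let $F$ be a smooth Finsler metric on a closed manifold, not necessarily reversible, whose Liouville measure has maximal entropy. Suppose either that $F$ is sufficiently $C^\infty$-close to a real hyperbolic metric in dimension at least three, or that the manifold has dimension three and the flag curvature of $F$ lies in $(-\frac{81}{64},-1]$. Then, up to finite covers and a constant time change, the geodesic flow of $F$ is smoothly conjugate to a real hyperbolic geodesic flow.
\end{coro}

One cannot conclude that $F$ is Riemannian. Moving the unit cotangent bundle by a small Hamiltonian diffeomorphism gives Finsler metrics with conjugate flows.

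\subsection{Local rigidity of boundary actions}
The next result uses Theorem \ref{theo:local} for contact forms which do not come from a Riemannian metric.

\begin{theo}\label{theo:boundary}
Let $\Lambda$ be the fundamental group of a closed real hyperbolic manifold of dimension $n+1\geq3$, and let $\rho_0$ be its action on the sphere at infinity $S^n$. There is $N$ such that every homomorphism $\rho:\Lambda\to\mathrm{Diff}^\infty(S^n)$ which is sufficiently $C^N$-close to $\rho_0$ on a finite generating set is $C^\infty$-conjugate to $\rho_0$.
\end{theo}

For $n=1$, Ghys \cite{Gh} proved that nearby actions are smoothly conjugate to Fuchsian ones, and we borrow from him the idea of turning an action into an Anosov flow. See Yue \cite{Yue} for earlier work in higher dimensions and Bowden--Mann \cite{BM} for topological stability.

\subsection{Strategy of the proof}
We show that $E^u$ and $E^s$ are smooth, in two steps.

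In Section \ref{sec:one} we show that one of them is smooth. Along a stable leaf, we measure how far $E^u$ is from being polynomial. This is in the spirit of the Anosov cocycle of Hurder--Katok \cite{HK} and of the templates of Tsujii--Zhang \cite{TZ}. We obtain a subbundle $\cA\subset S^2E^s$, and symmetrically $\cB\subset S^2E^u$. Equality \eqref{eq:equality} forces $\cA$ and $\cB$ to annihilate each other. Near a hyperbolic flow, one of them then vanishes because of the holonomy group. In dimension five the same follows from a low regularity version of Bott's vanishing theorem \cite{Bott}.

In Section \ref{sec:both} we pass from one bundle to both. This step would be empty for a reversible flow. When $E^u$ is smooth, the second derivatives of its holonomies define a H\"older function $\Gamma$ on each unstable leaf. Near a hyperbolic flow, $\Gamma$ is monotone at unit scale, hence at all scales, and Lebesgue's differentiation theorem gives uniform quasiconformality. In dimension five, $\Gamma$ produces entire weak solutions of the degenerate Monge--Amp\`ere equation, and a developability theorem shows that $\Gamma$ is a polynomial.

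\section{Preliminaries}\label{sec:prelim}
Until the end of Section \ref{sec:both}, $\varphi_t$ is a smooth pinched contact Anosov flow satisfying \eqref{eq:equality}, and $n\geq2$. We set $\theta=7/9$. We write $W^u,W^s$ for the strong foliations, and $E^{cu}=E^u\oplus\R X$, $E^{cs}=E^s\oplus\R X$.

The pairing $\langle u,s\rangle:=d\alpha(s,u)$ is a flow-invariant duality between $E^u$ and $E^s$. In particular $E^s$ is contracted at rates between $a$ and $b$. A small transversal to $X$, viewed as a local orbit space, is a symplectic manifold with two transverse Lagrangian foliations. Local strong leaves project diffeomorphically onto their leaves. We refer to \cite{FH} for the basic theory of Anosov flows.

\subsection{Regularity}
The bundles $E^u,E^s$ are $C^{1+\theta'}$ whenever $1+\theta'<2a/b$, see \cite{HPS,Has}. Since $2a/b>1+\theta$, we may fix such a $\theta'\in(\theta,1)$. The leaves are uniformly $C^\infty$.

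We use Journ\'e's lemma \cite{Jou}: a function which is uniformly $C^{k+\beta}$, $0<\beta<1$, along the leaves of two transverse continuous foliations with uniformly smooth leaves is $C^{k+\beta}$. Its norm is controlled by the leafwise bounds, the bounds on the leaves and their angle.

\begin{lemm}\label{lem:interp}
Let $g(\eta,x)$ be $C^{1+\theta'}$ on a product of balls, and suppose that $g(\eta,\cdot)$ is bounded in every $C^k$. Then $\eta\mapsto g(\eta,\cdot)$ is $C^{1+\theta}$ with values in every $C^k$.
\end{lemm}
\begin{proof}
The second difference $g(\eta+\delta,\cdot)+g(\eta-\delta,\cdot)-2g(\eta,\cdot)$ is $O(|\delta|^{1+\theta'})$ in $C^0$ and bounded in $C^K$ for every $K$. By interpolation with $K$ large, it is $O(|\delta|^{1+\theta})$ in $C^k$. This characterizes $C^{1+\theta}$ maps.
\end{proof}

The lemma applies to local leaves written as graphs and parametrized by a transversal.

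\subsection{Invariant densities}
The Liouville measure is the equilibrium state of minus the unstable Jacobian. So \eqref{eq:equality} holds if and only if this Jacobian is cohomologous to the constant $h=\Ent_{\mathrm{top}}(\alpha)>0$. Hence there are mutually dual positive densities $\varpi^s$ on $TM/E^{cs}\simeq E^u$ and $\varpi^u$ on $TM/E^{cu}\simeq E^s$ such that
\begin{equation}\label{eq:densities}
\varphi_t^*\varpi^s=e^{ht}\varpi^s,\qquad \varphi_t^*\varpi^u=e^{-ht}\varpi^u .
\end{equation}
Compare them with Riemannian densities, with infinitesimal Jacobian $J$. Along a stable leaf, the logarithm of the ratio varies by $\pm\int_0^\infty(J(\varphi_tz)-J(\varphi_tz'))\,dt$, and there is a similar formula along unstable leaves. Therefore $\varpi^s$ is uniformly $C^\infty$ along weak stable leaves, $\varpi^u$ is uniformly $C^\infty$ along weak unstable leaves, and both are $C^{1+\theta'}$ by Journ\'e's lemma.

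\subsection{Affine structures and parallel transport}
The leaves of a Lagrangian foliation carry a canonical affine structure \cite{Wei}. Its connection is dual to the derivative of the holonomy. Concretely, take Darboux coordinates $(q,p)$ on a local orbit space in which the stable leaves are graphs $p=\nabla S^\eta(q)$, with $S^\eta(0)=0$ and $\nabla S^\eta(0)=\eta$. Then
\begin{equation}\label{eq:affine}
q\longmapsto\partial_\eta S^\eta(q)
\end{equation}
is an affine chart of the leaf. By Lemma \ref{lem:interp} it is smooth in $q$, and it is $\theta$-H\"older in $\eta$ together with all its $q$-derivatives.

The flow is affine between stable leaves and contracts them. We therefore get global affine diffeomorphisms $e^s_z:E^s_z\to W^s(z)$, tangent to the identity at $0$, with $\varphi_t\circ e^s_z=e^s_{\varphi_tz}\circ d\varphi_t$. On bounded sets, $e^s_z$ and its derivatives are $\theta$-H\"older in $z$. We define $e^u_z$ in the same way.

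Along a stable leaf we transport $E^s$ by the affine structure and $E^u$ by duality. The latter transport is the derivative of the weak stable holonomy. Along unstable leaves we do the symmetric construction. This \emph{parallel transport}, which is that of Kanai's connection \cite{Kan}, commutes with the flow. Between nearby points $z,z'$ of a strong leaf it is $O(d(z,z'))$-close to the identity.

The densities $\varpi^u,\varpi^s$ are preserved by parallel transport. Indeed, the ratio between a transported density and the given one is flow-invariant, and it tends to $1$ as the two points approach each other. We call a subbundle of a tensor bundle \emph{parallel} if it is invariant under the flow and under transport along both $W^s$ and $W^u$.

If $\alpha_j\to\alpha_0$ in $C^\infty$, then the Reeb flows are pinched for large $j$, and the above bounds on bundles, leaves and affine charts are uniform in $j$. By compactness, the bundles converge in $C^1$ and the affine charts converge in $C^\infty_{\mathrm{loc}}$. So parallel transport along paths of bounded length converges.

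\subsection{Flows with smooth splitting}
The flow is \emph{uniformly quasiconformal} if $\|d\varphi_t|_{E^u}\|\,\|(d\varphi_t|_{E^u})^{-1}\|$ is bounded on $M\times\R$. By duality the same then holds for $E^s$. We use two known theorems.
\begin{itemize}
\item[(S)] A smooth uniformly quasiconformal contact Anosov flow with $n\geq2$ has $C^\infty$ bundles $E^u$ and $E^s$ \cite{Sad}.
\item[(BFL)] Suppose that a smooth contact Anosov flow with $n\geq 2$ has $C^\infty$ bundles $E^u$ and $E^s$. Then a finite cover of it is $C^\infty$-conjugate to the flow of $X_1/(c+\beta(X_1))$. Here $X_1$ is the geodesic field of a closed negatively curved locally symmetric manifold $M_1$, $c>0$ is a constant, and $\beta$ is a closed one-form on $SM_1$ \cite{BFL}.
\end{itemize}

\begin{prop}\label{prop:smooth}
If $E^u$ and $E^s$ are $C^\infty$, then a finite cover of $\varphi_t$ is $C^\infty$-conjugate to a constant time change of the geodesic flow of a closed real hyperbolic manifold.
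\end{prop}
\begin{proof}
Apply (BFL). Ratios of Lyapunov exponents of closed orbits are unaffected by time changes, so pinching forces $M_1$ to be real hyperbolic. Normalize its curvature to $-1$. On a closed geodesic $\gamma$ of length $|\gamma|$, \eqref{eq:densities} gives $n|\gamma|=h(c|\gamma|+\int_\gamma\beta)$. As $n\geq2$, the class of $\beta$ comes from $M_1$, so $\int_\gamma\beta$ changes sign when $\gamma$ is reversed. Hence all these integrals vanish and $\beta$ is exact. A smooth shift along the orbits then removes $\beta$.
\end{proof}

\section{Smoothness of one of the two bundles}\label{sec:one}
\subsection{The bundles $\cA$ and $\cB$}
The Lagrangian complements of $E^s$ in $\ker\alpha$ form an affine bundle modelled on $S^2E^s$. Fix a smooth section $L$ of it and put $L_k=\varphi_k^*L$.

Fix an integer $\ell\geq5$. A \emph{test measure} on $W^s(z)$ is a finitely supported signed measure $m$ which annihilates all polynomials of degree at most $\ell$ in the affine coordinates. Using parallel transport, $m$ can be applied to a section of $S^2E^s$, and the result lies in $S^2E^s_z$. Define
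\[
\cT(m)=\lim_{k\to+\infty}m(E^u-L_k),\qquad
\cA_z=\mathrm{Span}\{\cT(m)\mid m\text{ a test measure on }W^s(z)\}.
\]
Reversing time, we define $\cT'(m')$ for test measures $m'$ on $W^u(z)$, and $\cB_z\subset S^2E^u_z$.

\begin{lemm}\label{lem:A}
For $\ell$ large enough, the following statements and their analogues for $\cB$ hold.
\begin{enumerate}
\item The limit exists, does not depend on $L$, and commutes with the flow. If $m$ is supported within distance $\varepsilon\leq1$ of $z$, then $|\cT(m)-m(E^u-L)|\leq C\|m\|\varepsilon^{\ell+1}$.
\item $\cA$ vanishes identically if and only if $E^u$ is $C^\infty$. In that case the $C^k$ norms of $E^u$ are bounded uniformly for $\alpha$ in a $C^\infty$-convergent sequence.
\item $\cA$ is a continuous parallel subbundle.
\end{enumerate}
\end{lemm}
\begin{proof}
Let $\sigma$ be a section of $S^2E^s$ which is uniformly smooth along stable leaves. In affine coordinates, the leafwise derivatives of $\varphi_k^*\sigma$ of any order $i\geq\ell+1$ are $O(e^{-ck})$, where $c=(\ell+1)a-2b>0$. In particular $m(\varphi_k^*\sigma)=O(\|m\|\varepsilon^{\ell+1}e^{-ck})$. Applying this to $\sigma_k:=L_{k+1}-L_k=\varphi_k^*(L_1-L)$ gives the convergence and the estimate in (1). Applying it to the difference of two choices of $L$ gives independence of $L$, and hence equivariance.

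If $E^u$ is smooth we may take $L=E^u$, so $\cA=0$. Conversely, assume $\cA=0$. Subtract from each $\sigma_k$ its Taylor polynomial of degree $\ell$ at $z$, and sum over $k$. This gives a section $G$ over $W^s(z)$, uniformly smooth on the unit ball, such that every test measure annihilates $E^u-L-G$. The latter is therefore a polynomial of degree at most $\ell$. It is bounded on the unit ball, so its coefficients are bounded. Thus $E^u$ is uniformly smooth along stable leaves. It is always so along weak unstable leaves, and Journ\'e's lemma proves (2).

For (3), fix a test measure on $\R^n$. Using $e^s_z$ and a local $C^1$ frame of $E^s$, transplant it to a measure $m_z$ on $W^s(z)$. The $C^1$ norm of $\sigma_k$ on $M$ is $O(e^{\lambda k})$, with $\lambda$ independent of $\ell$. So $z\mapsto m_z(\sigma_k)$ has supremum $O(e^{-ck})$ and $\theta$-H\"older norm $O(e^{\lambda k})$. Hence $z\mapsto\cT(m_z)$ is H\"older with any exponent smaller than $\theta c/(c+\lambda)$. For large $\ell$ it is $\frac14$-H\"older.

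It follows that the set where $\dim\cA_z$ is maximal is open. By construction $\cA$ is invariant under the flow and under stable transport. Weak stable leaves are dense, so this open set is $M$, and $\cA$ is a $\frac14$-H\"older subbundle.

Finally let $z'\in W^u(z)$. The angle between $\cA_{\varphi_{-t}z'}$ and the transport of $\cA_{\varphi_{-t}z}$ is $O(e^{-at/4})$. The action of $d\varphi_t$ on $S^2E^s$ multiplies angles by $O(e^{2(b-a)t})$, and $2(b-a)<a/4$. Letting $t\to+\infty$, we see that $\cA$ is invariant under unstable transport.
\end{proof}

\subsection{Orthogonality}
We now use \eqref{eq:equality}.

\begin{prop}\label{prop:orth}
The bundles $\cA$ and $\cB$ annihilate each other under the duality between $S^2E^s$ and $S^2E^u$.
\end{prop}
\begin{proof}
By continuity it is enough to consider a periodic point $z$. Take Darboux coordinates $(x,y)$ on the local orbit space at $z$ such that $W^u(z)=\{y=0\}$ and $W^s(z)=\{x=0\}$. After two cotangent lifts, we may assume that $x$ and $y$ are affine coordinates on these two leaves.

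Write the unstable leaf through $(0,s)$ as $y=U_s(x)$, and the stable leaf through $(u,0)$ as $x=V_u(y)$. Along these leaves, write
\[
\varpi^u=e^{f_s(x)}\Big|\bigwedge_i\big(dy-DU_s(x)dx\big)_i\Big|,\qquad
\varpi^s=e^{f'_u(y)}\Big|\bigwedge_i\big(dx-DV_u(y)dy\big)_i\Big| .
\]
The product of the two densities is a constant multiple of $|dx\,dy|$. So at the intersection point $(x,y)$ of the two leaves,
\begin{equation}\label{eq:identity}
f_s(x)+f'_u(y)+\log\det\big(I-DU_s(x)DV_u(y)\big)=\mathrm{const}.
\end{equation}

Let $j(s)$ be the vector of Taylor coefficients at $x=0$ of $U_s$, of orders $1$ to $\ell$, and of $f_s$, of orders $0$ to $\ell$. Define $j'(u)$ in the same way from $V_u$ and $f'_u$. By Lemma \ref{lem:interp}, $j$ and $j'$ are $C^{1+\theta}$. Among their components are the slopes $T(s)=DU_s(0)$ and $T'(u)=DV_u(0)$, which vanish at the origin.

In the left side of \eqref{eq:identity}, replace the four functions by polynomials with coefficients $j,j'$, keeping $U_s(0)=s$ and $V_u(0)=u$. Evaluate at the intersection point of the two polynomial graphs. By the implicit function theorem, this defines a smooth function $\Phi(s,u,j,j')$ near $o=(0,0,j(0),j'(0))$. For $|s|,|u|\leq\varepsilon$ we have
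\[
\Phi(s,u,j(s),j'(u))=\mathrm{const}+O(\varepsilon^{\ell}).
\]
When $s=u=0$ the intersection point is the origin, so that $\Phi(0,0,j,j')=f(0)+f'(0)+\log\det(I-TT')$. Hence $\partial_j\partial_{j'}\Phi(o)$ is the bilinear form $-\tr(\delta T\,\delta T')$.

Write $j=j_1+r$ and $j'=j_1'+r'$, where $j_1,j_1'$ are the first order Taylor polynomials and $r,r'=O(\varepsilon^{1+\theta})$. Taylor's formula gives
\begin{align*}
\Phi(s,u,j,j')={}&\Phi(s,u,j,j_1')+\Phi(s,u,j_1,j')-\Phi(s,u,j_1,j_1')\\
&+\partial_j\partial_{j'}\Phi(o)(r,r')+O(\varepsilon^{3+2\theta}).
\end{align*}
The first term on the right is smooth in $u$, uniformly in $s$. The second and third are smooth in $s$, uniformly in $u$.

Let $m,m'$ be test measures of bounded total variation, supported in the $\varepsilon$-balls of $W^s(z)$ and $W^u(z)$. Integrating against $m\otimes m'$ makes these three terms $O(\varepsilon^{\ell+1})$. As $\ell\geq5>3+2\theta$, we obtain $\tr(m(T)\,m'(T'))=O(\varepsilon^{3+2\theta})$. Now $T$ differs from $E^u-L$ by a section which is smooth along $W^s(z)$, and similarly for $T'$. Lemma \ref{lem:A}(1) therefore yields
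\begin{equation}\label{eq:small}
\langle\cT(m),\cT'(m')\rangle=O(\varepsilon^{3+2\theta}).
\end{equation}

Let $\tau$ be the period of $z$, and let $P$ denote the action of $d\varphi_\tau$ on tensors at $z$. Given arbitrary test measures $m,m'$, apply \eqref{eq:small} to $(\varphi_{k\tau})_*m$ and $(\varphi_{-k\tau})_*m'$, for which $\varepsilon=O(e^{-ak\tau})$. We get
\[
\langle P^{2k}\cT(m),\cT'(m')\rangle=O\big(e^{-(3+2\theta)ak\tau}\big).
\]
The left side satisfies a linear recurrence in $k$ whose characteristic roots have modulus at least $e^{-4b\tau}$. Since $(3+2\theta)a=\frac{41}9a>\frac92a>4b$, it vanishes for all $k\geq0$, and in particular for $k=0$.
\end{proof}

Observe that neither $\cA$ nor $\cB$ can be a line bundle spanned at some point by a definite tensor. Being parallel, it would be definite everywhere and would define a continuous invariant conformal structure. Then (S) and Lemma \ref{lem:A}(2) would give $\cA=\cB=0$.

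\subsection{Flows near a hyperbolic geodesic flow}
\begin{prop}\label{prop:onelocal}
Let $\alpha_j\to\alpha_0$ in $C^\infty(SM_0)$, where each $\alpha_j$ satisfies \eqref{eq:equality}. Then for large $j$, one of $\cA_j,\cB_j$ vanishes.
\end{prop}
\begin{proof}
Suppose that both are nonzero along a subsequence. Fix $z$ and pass to limits $\cA_\infty\subset S^2E^s_z$ and $\cB_\infty\subset S^2E^u_z$. They are nonzero and annihilate each other.

For the geodesic flow, parallel transport is the action of the two horospherical subgroups on the frame bundle. These subgroups generate $\mathrm{SO}_0(n+1,1)$. So every element of $\mathrm{SO}(n)$ is the transport along some loop at $z$ made of stable and unstable segments. Such a loop is approximated by a path of the same kind for $\alpha_j$. By the local product structure, this path can be closed up by short stable, unstable and flow segments. Consequently $\cA_\infty$ and $\cB_\infty$ are $\mathrm{SO}(n)$-invariant.

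The only proper nonzero invariant subspaces of $S^2\R^n$ are the line spanned by the metric and the space of trace-free tensors. Thus one of $\cA_\infty,\cB_\infty$ is that line. For large $j$, this contradicts the observation above.
\end{proof}

\subsection{Dimension five}
\begin{lemm}\label{lem:line}
If $n=2$, no finite cover of $M$ carries a continuous parallel line field $F\subset E^u$.
\end{lemm}
\begin{proof}
Suppose that $F$ exists, and let $F^\perp\subset E^s$ be its annihilator, which is also parallel. After a further finite cover, both are orientable. The field $F$ is smooth along weak unstable leaves and $F^\perp$ is smooth along weak stable leaves. They determine each other through a $C^{1+\theta}$ duality, so both are $C^{1+\theta}$ by Journ\'e's lemma.

Choose $C^{1+\theta}$ one-forms $\zeta,\zeta'$ with kernels $\cG=F\oplus E^{cs}$ and $\cG'=F^\perp\oplus E^{cu}$. Then $\varphi_t^*\zeta=e^{J_t}\zeta$ and $\varphi_t^*\zeta'=e^{J'_t}\zeta'$. Here $J_t$ is the logarithmic expansion of $E^u/F$, and $-J'_t$ is that of $F$. By \eqref{eq:densities}, we can normalize the forms so that $J_t-J'_t=ht$.

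On $\cG$ we have $\varphi_t^*d\zeta=e^{J_t}d\zeta$. For $v\in F\oplus E^s$ and $w\in E^s$, this gives $|d\zeta(v,w)|\leq Ce^{(b-2a)t}\to0$. Moreover $\iota_Xd\zeta$ is a multiple of $\zeta$. Hence $d\zeta=\eta\wedge\zeta$ for a $C^\theta$ form $\eta$. In the same way $d\zeta'=\eta'\wedge\zeta'$.

On $\cG$ we have $\varphi_t^*\eta=\eta+dJ_t$ and $\eta(X)=\partial_tJ_t|_{t=0}$, and similarly for $\eta'$ on $\cG'$. So the restriction of $\eta-\eta'-h\alpha$ to $\cG\cap\cG'=F\oplus F^\perp\oplus\R X$ is flow-invariant and vanishes on $X$. By hyperbolicity it is zero. Adding multiples of $\zeta$ to $\eta$ and of $\zeta'$ to $\eta'$, we can arrange that
\[
\eta-\eta'=h\alpha .
\]

Differentiating $d\zeta=\eta\wedge\zeta$ gives $\zeta\wedge d\eta=0$ as distributions. Let $\eta_\varepsilon$ be a mollification of $\eta$ at scale $\varepsilon$, so that $d\eta_\varepsilon=O(\varepsilon^{\theta-1})$. In a chart, with mollifier $\chi_\varepsilon$,
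\[
(\zeta\wedge d\eta_\varepsilon)(x)=\int\chi_\varepsilon(x-y)\,(\zeta(x)-\zeta(y))\wedge d\big(\eta-\eta(x)\big)(y)=O(\varepsilon^\theta),
\]
by an integration by parts. A partition of unity only adds terms of the same size. So $d\eta_\varepsilon$ is divisible by $\zeta$ up to $O(\varepsilon^\theta)$, and $(d\eta_\varepsilon)^2=O(\varepsilon^{2\theta-1})$.

The form $\eta'_\varepsilon=\eta_\varepsilon-h\alpha$ is $O(\varepsilon)$-close in $C^1$ to the mollification of $\eta'$. Hence $(d\eta'_\varepsilon)^2=O(\varepsilon^{2\theta-1})$ as well. By Stokes' theorem,
\[
h^3\int\alpha\wedge(d\alpha)^2=\int(\eta_\varepsilon-3\eta'_\varepsilon)\wedge(d\eta_\varepsilon)^2+\int(3\eta_\varepsilon-\eta'_\varepsilon)\wedge(d\eta'_\varepsilon)^2 .
\]
The right side tends to $0$, which is absurd since $\alpha$ is a contact form.
\end{proof}

\begin{prop}\label{prop:onefive}
If $n=2$, one of $E^u,E^s$ is $C^\infty$.
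\end{prop}
\begin{proof}
Otherwise $\cA$ and $\cB$ are nonzero. Their ranks add up to at most three by Proposition \ref{prop:orth}, so one of them is a line bundle. We have seen that it is not definite. If it is degenerate, it determines a parallel line field in $E^s$ or $E^u$. If it is indefinite, it determines a pair of line fields, each of them parallel on a double cover. Passing to the annihilator if necessary, we contradict Lemma \ref{lem:line}.
\end{proof}

\section{From one bundle to both}\label{sec:both}
In this section we assume in addition that $E^u$ is $C^\infty$.

\subsection{Derivatives of the unstable holonomy}
Let $z\in M$, $u\in E^u_z$ and $z'=e^u_z(u)$. We identify the fibres of $E^u$ and $E^s$ over $W^u(z)$ by parallel transport. Read in the charts $e^s_z$ and $e^s_{z'}$, the weak unstable holonomy from $W^s(z)$ to $W^s(z')$ is a smooth germ $\psi_{z,u}$ of $(E^s_z,0)$, tangent to the identity. It satisfies
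\begin{equation}\label{eq:psi}
\psi_{z,u+w}=\psi_{z',w}\circ\psi_{z,u},\qquad
\psi_{\varphi_tz,\,d\varphi_tu}=d\varphi_t\circ\psi_{z,u}\circ d\varphi_t^{-1}.
\end{equation}
Put $\Gamma_z(u)=D^2\psi_{z,u}(0)$ and $\Sigma_z(u)=D^3\psi_{z,u}(0)$. The chain rule gives
\begin{align}
\Gamma_z(u+w)-\Gamma_z(u)&=\Gamma_{z'}(w),\label{eq:coc2}\\
\big(\Sigma_z(u+w)-\Sigma_z(u)\big)(s,s,s)&=\Sigma_{z'}(w)(s,s,s)+3\,\Gamma_{z'}(w)\big(s,\Gamma_z(u)(s,s)\big).\label{eq:coc3}
\end{align}

\begin{lemm}\label{lem:Gamma}
The following hold.
\begin{enumerate}
\item For $|u|\leq1$, $|\Gamma_z(u)|\leq C|u|^\theta$ and $|\Sigma_z(u)|\leq C|u|^{2\theta}$.
\item For each $s$, the map $u\mapsto\Gamma_z(u)(s,s)\in E^s_z=(E^u_z)^*$ is the differential of a function on $E^u_z$.
\item $\tr\Gamma_z(u)(s,\cdot)=-h\langle u,s\rangle$.
\item If every $\Gamma_z$ is a polynomial in $u$ of degree at most two, then $E^s$ is $C^\infty$.
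\end{enumerate}
\end{lemm}
\begin{proof}
Choose $t\geq0$ with $|d\varphi_tu|=1$, so that $e^{-bt}\leq C|u|$. By \eqref{eq:psi} and compactness, $|D^k\psi_{z,u}(0)|\leq Ce^{(b-ka)t}\leq C|u|^{ka/b-1}$ for $k=2,3$. This gives (1), because $2a/b-1>\theta$ and $3a/b-1>2\theta$.

By \eqref{eq:coc2}, the remaining statements are local. Since the unstable foliation is smooth, there are coordinates $(q,p,t)$ centred at $z$ with $\alpha=dt-p\cdot dq$, in which the strong unstable leaves are $\{q,t\text{ constant}\}$. Then $p$ is an affine coordinate on $W^u(z)$, and $\langle u,s\rangle=p\cdot s$.

The strong stable leaf through $(0,p,0)$ is $\{(q,\nabla S^p(q),S^p(q))\}$, and weak unstable holonomies preserve $q$. Let $T'(p)=\nabla^2S^p(0)$ be the slope of $E^s$. By \eqref{eq:affine}, the affine chart of this leaf is
\[
\Psi^p(q)=\partial_pS^p(q)=q+\tfrac12\partial_pT'(p)(q,q)+O(|q|^3).
\]
Thus $\psi_{z,p}=\Psi^p\circ(\Psi^0)^{-1}$ and $\Gamma_z(p)=\partial_pT'(p)-\partial_pT'(0)$, which proves (2).

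Under the hypothesis of (4), $T'$ is a bounded polynomial of degree at most three on each unstable plaque. So $E^s$ is uniformly smooth along unstable leaves, and Journ\'e's lemma applies.

Finally, $\varpi^u$ is parallel along unstable leaves and satisfies \eqref{eq:densities}, so it has the form $e^{-ht}\varrho(q)|dq|$. It is also constant in the affine chart of each stable leaf. Hence $\det D\Psi^p(q)=e^{-hS^p(q)}\varrho(q)/\varrho(0)$. Differentiating at $q=0$ and subtracting the same identity for $p=0$ gives (3).
\end{proof}

\subsection{Flows near a hyperbolic geodesic flow}
Consider the flow-invariant function
\[
G_z(u,s)=\langle u,\Gamma_z(u)(s,s)\rangle+2\langle u,s\rangle^2,
\]
which is a quadratic form in $s$.

\begin{prop}\label{prop:monotone}
If $G_z(u,s)>0$ for all $z$ and all unit vectors $u\in E^u_z$, $s\in E^s_z$, then the flow is uniformly quasiconformal.
\end{prop}
\begin{proof}
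By compactness and invariance, there is $c>0$ such that
\begin{equation}\label{eq:lower}
G_z(u,s)\geq c\,|d\varphi_ts|^2\qquad\text{whenever }|d\varphi_tu|=1 .
\end{equation}
In particular $G_z(u,s)>0$ for all nonzero $u$ and $s$. Fix $z,u,s$, and set
\[
g(\tau)=\langle u,\Gamma_z(\tau u)(s,s)\rangle+2\tau\langle u,s\rangle^2,\qquad z_\tau=e^u_z(\tau u).
\]
By \eqref{eq:coc2}, $g(\tau+\varepsilon)-g(\tau)=\varepsilon^{-1}G_{z_\tau}(\varepsilon u,s)$. So $g$ is increasing, and therefore differentiable almost everywhere. At a point of differentiability, $G_{z_\tau}(\varepsilon u,s)=O(\varepsilon^2)$. Taking $\varepsilon=|d\varphi_tu|^{-1}$ in \eqref{eq:lower}, we find that $|d\varphi_tu|\,|d\varphi_ts|$ is bounded for $t\geq0$ at the point $z_\tau$.

Let $u$ and $s$ run through parallel bases along an unstable leaf, and apply Fubini's theorem. It follows that
\[
K(z,t):=\|d\varphi_t|_{E^u_z}\|\,\|(d\varphi_t|_{E^u_z})^{-1}\|,
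\]
which by duality is comparable to $\|d\varphi_t|_{E^u_z}\|\,\|d\varphi_t|_{E^s_z}\|$, is bounded in $t\geq0$ for almost every $z$. By ergodicity we may choose such a $z$ with dense forward orbit. Since $K(\varphi_{t'}z,t)\leq K(z,t')K(z,t+t')$, continuity shows that $K$ is bounded on $M\times[0,\infty)$, and hence on $M\times\R$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:local}]
If the theorem fails for all $N$ and $\epsilon$, there is a sequence of counterexamples $\alpha_j\to\alpha_0$ in $C^\infty$. By Proposition \ref{prop:onelocal}, one of $\cA_j,\cB_j$ vanishes for large $j$. The antipodal map of $SM_0$ sends $\alpha_0$ to $-\alpha_0$. Composing it with time reversal if necessary, we may assume that $\cA_j=0$. By Lemma \ref{lem:A}(2), the bundles $E^u_j$ are bounded in $C^\infty$, so they converge in $C^\infty$. Hence the functions $G^j$ converge to $G^0$, uniformly on unit vectors.

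For the geodesic flow, the affine charts of the stable leaves are stereographic projections of the sphere at infinity. So $\psi_{z,u}$ is a M\"obius transformation tangent to the identity at $0$:
\[
\psi_{z,u}(s)=\frac{s+|s|^2v}{1+2\,v\cdot s+|v|^2|s|^2},\qquad \Gamma_z(u)(s,s)=2|s|^2v-4(v\cdot s)s,
\]
for some $v\in E^s_z$. The trace of $\Gamma_z(u)(s,\cdot)$ is $-2n\,v\cdot s$, and $h=n$. So Lemma \ref{lem:Gamma}(3) gives $2\,v\cdot s=\langle u,s\rangle$ for all $s$. Giving $E^u$ the norm dual to that of $E^s$, we obtain $G^0_z(u,s)=|u|^2|s|^2$.

Proposition \ref{prop:monotone} therefore applies for large $j$. By (S) and Proposition \ref{prop:smooth}, a finite cover of the Reeb flow $\varphi$ of $\alpha_j$ is smoothly conjugate, by a map $\kappa_1$, to a constant time change of the geodesic flow of a closed hyperbolic manifold $M_1$.

It remains to remove the finite cover, which is $SM_0'$ for a finite cover $M_0'$ of $M_0$. By structural stability, $\varphi$ is orbit equivalent to the geodesic flow of $M_0$ by a map homotopic to the identity. By Mostow rigidity, the isomorphism $\pi_1(M_0')\to\pi_1(M_1)$ induced by $\kappa_1$ comes from an isometry $I$. Hence corresponding closed orbits of $\varphi$ and of the geodesic flow of $M_0$ have proportional periods. After a constant time change, Liv\v sic's theorem gives a continuous conjugacy $\kappa$, homotopic to the identity, from the geodesic flow of $M_0$ to $\varphi$.

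Lift $\kappa$ to $SM_0'$. Then $dI^{-1}\circ\kappa_1\circ\kappa$ commutes with the geodesic flow and acts trivially on the fundamental group. It thus preserves every orbit, and by transitivity it is a constant time shift. So $\kappa$ is a smooth diffeomorphism, and $\alpha_j$ is not a counterexample.
\end{proof}

\subsection{Dimension five}
For a $C^1$ function $f$ on a planar domain, the very weak Hessian determinant is the distribution $\mathrm{Det}\,\nabla^2f=-\frac12\,\mathrm{curl}\,\mathrm{curl}(\nabla f\otimes\nabla f)$. It is the limit of $\det\nabla^2f_\varepsilon$ for the mollifications $f_\varepsilon$ of $f$. We use the following theorem of Lewicka--Pakzad \cite{LP}; see also De Lellis--Pakzad \cite{DP}.
\begin{itemize}
\item[(D)] Let $\Omega\subset\R^2$ be a disc and $f\in C^{1+\beta}(\overline\Omega)$ with $\beta>2/3$ and $\mathrm{Det}\,\nabla^2f=0$. Then every point of $\Omega$ either has a neighbourhood on which $\nabla f$ is constant, or lies on a segment with both ends on $\partial\Omega$ along which $\nabla f$ is constant.
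\end{itemize}

If $f$ is such a solution on the whole plane, then $\nabla f$ is invariant under translation along some line. Indeed, let $Z$ be the set where $\nabla f$ is not locally constant. Using larger and larger discs, we find through each point of $Z$ a full line on which $\nabla f$ is constant. If all these lines are parallel, the claim follows. If two of them cross, every other one meets one of those two. Then $\nabla f$ takes a single value on $Z$, so it is constant.

\begin{prop}\label{prop:MA}
If $n=2$, then $E^s$ is $C^\infty$.
\end{prop}
\begin{proof}
Fix $z$ and drop it from the notation. For $s\in E^s$, define
\[
V_s(u)=\Gamma(u)(s,s)+\tfrac h2\langle u,s\rangle s,\qquad u\in E^u .
\]
By Lemma \ref{lem:Gamma} and \eqref{eq:coc2}, $V_s=\nabla f_s$ for a function $f_s\in C^{1+\theta}_{\mathrm{loc}}(E^u)$.

\textbf{The Monge--Amp\`ere equation.} Let $s\neq0$. Choose a basis $e_1=s$, $e_2$ of $E^s$, and dual coordinates $u_i=\langle u,e_i\rangle$ on $E^u$. Write $\Gamma(u)(e_i,e_j)=\sum_k\Gamma^k_{ij}e_k$, and put $A=\Gamma^1_{11}$, $B=\Gamma^2_{11}$. Then $V_s=(\widetilde A,B)$, with $\widetilde A=A+\frac h2u_1$. The trace identity gives $\Gamma^2_{12}=-hu_1-A$.

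Let $\Delta$ denote the increment from $u$ to $u+w$. By \eqref{eq:coc2} and Lemma \ref{lem:Gamma}(1), the second component of \eqref{eq:coc3} reads
\[
\tfrac13\Delta\Sigma^2_{111}=A\,\Delta B+B\,\Delta(-hu_1-A)+O(|w|^{2\theta}),
\]
locally uniformly in $u$. So the function $Y=\frac13\Sigma^2_{111}-AB$ satisfies
\[
\Delta Y=-2B\,\Delta\widetilde A+O(|w|^{2\theta}).
\]
Integrate this against the gradient of a mollifier at scale $\varepsilon$. Since $B-B_\varepsilon=O(\varepsilon^\theta)$ and $\nabla\widetilde A_\varepsilon=O(\varepsilon^{\theta-1})$, we get
\[
\nabla Y_\varepsilon=-2B_\varepsilon\nabla\widetilde A_\varepsilon+O(\varepsilon^{2\theta-1}).
\]
Taking the curl shows that $d\widetilde A_\varepsilon\wedge dB_\varepsilon\to0$ as distributions. In other words, $\mathrm{Det}\,\nabla^2f_s=0$. As $\theta>2/3$, (D) shows that $V_s$ is invariant under translation along some line $l_s\subset E^u$.

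\textbf{Comparing the lines $l_s$.} The map $s\mapsto V_s$ is quadratic. So every $V_s$ is a linear combination of $V_{s_1},V_{s_2},V_{s_3}$ as soon as $s_1,s_2,s_3$ are pairwise non-parallel.

Suppose that three such vectors have the same line $\R e$. Then every $V_s$ is invariant under translation by $e$. Since $V_s(0)=0$, we get $V_s(e)=0$ for all $s$, and polarization gives
\[
\Gamma(e)(s,s')=-\tfrac h4\big(\langle e,s\rangle s'+\langle e,s'\rangle s\big).
\]
Its trace in $s'$ is $-\frac{3h}4\langle e,s\rangle$. As $h>0$, this contradicts Lemma \ref{lem:Gamma}(3).

We can therefore find four pairwise non-parallel vectors $s_i$ whose lines are pairwise distinct. Each $V_{s_i}$ is a continuous function of one linear variable. It is a combination of the other three, so it is annihilated by the composition of difference operators along their three lines. Hence it is a polynomial of degree at most two. The same then holds for every $V_s$, and so for $\Gamma$. We conclude by Lemma \ref{lem:Gamma}(4).
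\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:five}]
Assume \eqref{eq:equality}. By Proposition \ref{prop:onefive}, after replacing $\alpha$ by $-\alpha$ if necessary, $E^u$ is smooth. By Proposition \ref{prop:MA}, so is $E^s$, and Proposition \ref{prop:smooth} applies. Conversely, a hyperbolic geodesic flow has constant unstable Jacobian. Equality \eqref{eq:equality} is invariant under finite covers, smooth conjugacies and constant time changes.
\end{proof}

\section{Boundary actions}
\begin{proof}[Proof of Theorem \ref{theo:boundary}]
Let $\mathcal J$ be the bundle of one-jets of positive densities on $S^n$. In a chart $q$, such a jet is described by the logarithm $t$ of the density and by its differential $p$. The contact form $\alpha_{\mathcal J}=dt-p\cdot dq$ and the transverse density $e^t|dq|$ are invariant under all diffeomorphisms of $S^n$.

Let $\nu_x$ be the visual density of $x\in\mathbb H^{n+1}$. The map $(x,q)\mapsto j^1_q\nu_x$ is a $\rho_0$-equivariant diffeomorphism from $S\mathbb H^{n+1}=\mathbb H^{n+1}\times S^n$ onto $\mathcal J$. It pulls $\alpha_{\mathcal J}$ back to $n\alpha_0$. The fibres of $\mathcal J\to S^n$ correspond to the weak stable leaves.

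Choose $\chi\in C^\infty_c(\mathbb H^{n+1})$, $\chi\geq0$, with $\sum_{\gamma\in\Lambda}\chi(\gamma^{-1}x)=1$. Let $w_x(q)$ be the centre of mass of the points $\rho_0(\gamma)\rho(\gamma)^{-1}q$, with weights $\chi(\gamma^{-1}x)$, for the visual round metric at $x$. If $\rho$ is close to $\rho_0$, then $w_x$ is a diffeomorphism, close to the identity for $x$ in a fixed compact set. Moreover $w_{\gamma x}\circ\rho(\gamma)=\rho_0(\gamma)\circ w_x$. Hence
\[
\mathcal D:S\mathbb H^{n+1}\to\mathcal J,\qquad \mathcal D(x,q)=j^1_{w_x^{-1}(q)}(w_x^*\nu_x),
\]
intertwines the standard action with the action induced by $\rho$. On a compact fundamental domain it is close to the previous diffeomorphism, so it is a local diffeomorphism. The form $\frac1n\mathcal D^*\alpha_{\mathcal J}$ descends to a contact form $\alpha$ on $SM_0$, where $M_0=\Lambda\backslash\mathbb H^{n+1}$. It is close to $\alpha_0$, with a loss of finitely many derivatives.

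Let $\pi:S\mathbb H^{n+1}\to S^n$ be the composition of $\mathcal D$ with the projection. Its fibres define a foliation of $SM_0$ which is invariant under the Reeb flow of $\alpha$. Its tangent bundle is close to $E^{cs}$, hence equal to it. The time-$\tau$ map multiplies the transverse density $\mathcal D^*(e^t|dq|)$ by $e^{n\tau}$. So the unstable Jacobian is cohomologous to a constant, and $\alpha$ satisfies \eqref{eq:equality}.

Theorem \ref{theo:local} gives a smooth conjugacy from a constant time change of the geodesic flow to the Reeb flow of $\alpha$, homotopic to the identity. Let $\kappa$ be its $\Lambda$-equivariant lift. The submersion $\pi\circ\kappa$ is constant on the weak stable leaves of the geodesic flow. It therefore induces a local diffeomorphism of $S^n$ which intertwines $\rho_0$ and $\rho$. Since $n\geq2$, this map is a diffeomorphism.
\end{proof}

\end{document}
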